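\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\kC}{\mathcal{C}}
\newcommand{\kE}{\mathcal{E}}
\newcommand{\kF}{\mathcal{F}}
\newcommand{\kH}{\mathcal{H}}
\newcommand{\kW}{\mathcal{W}}
\newcommand{\e}{\varepsilon}
\newcommand{\var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sgn}{\operatorname{sgn}}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{theo}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[The interface of the disordered ferromagnet]{The interface of the three-dimensional disordered ferromagnet is delocalized and superconcentrated}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We study the ground state of the Ising ferromagnet on $\Z^3$ with independent random couplings and Dobrushin boundary conditions. Its interface is the anchored minimal cut of first passage percolation. We prove that arbitrarily weak disorder delocalizes it: above most points of an $n\times n$ base, it is unlikely to visit any given interval of $o(\sqrt{\log n})$ heights. We also prove that its energy has variance $O(n^2/\log\log n)$. The proof joins the entropy method and the lattice animal bound, used together by Can and Nakajima for the frog model, to a multiscale version of spatial averaging.
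\end{abstract}

\section{Introduction}

The disordered ferromagnet is the Ising model on $\Z^d$ with independent positive random couplings. If the boundary spins take one value above a horizontal plane and the other value below it, the ground state contains an interface between the two phases. Large area is expensive, which favours a flat interface, while the disorder attracts it to regions of weak couplings. The question is which effect wins.

Without disorder, Dobrushin \cite{Do} showed that the interface in $\Z^3$ is rigid even at small positive temperatures. Huse and Henley \cite{HH} predicted that random couplings make it rough. Bovier and K\"ulske studied the solid-on-solid approximation, in which overhangs are forbidden. They proved rigidity under weak disorder for $d\ge4$ \cite{BK1}, and, by the argument of Aizenman and Wehr \cite{AW}, the absence of translation-covariant interface states for $d=3$ \cite{BK2}. For the ferromagnet itself, Bassan, Gilboa and Peled \cite{BGP} proved localization when $d\geq4$ and the couplings are sufficiently concentrated. Power-law roughness is known for real-valued surfaces with quadratic elastic energy \cite{DEHP}, where small displacements are cheap. On the lattice, every step of the interface has a cost proportional to its length. To our knowledge, delocalization of the ferromagnet's interface in the physical dimension $d=3$ has remained open.

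We now define the model. Let $(J_e)$ be i.i.d.\ weights on the edges of $\Z^3$. Throughout the paper we assume that
\begin{equation}\label{ass}
\text{$J_e$ has a density on $[a,b]\subset(0,\infty)$, bounded away from $0$ and $\infty$.}
\end{equation}
For example, $J_e$ may be uniform on an arbitrarily short interval. Put $\Lambda=\{1,\dots,n\}^2$, $\kC=\Lambda\times\Z$ and $\sigma^0(v)=\mathbf 1\{v_3\le0\}$. A configuration $\sigma:\Z^3\to\{0,1\}$ is \emph{admissible} if it differs from $\sigma^0$ at finitely many vertices, all in $\kC$. Its \emph{cut} $\partial\sigma$ consists of the edges that have an endpoint in $\kC$ and on which $\sigma$ is not constant. The ground energy is
$$\tau_n=\min_{\sigma\text{ admissible}}\ \sum_{e\in\partial\sigma}J_e ,$$
and the \emph{interface} $S$ is the cut of the minimizer. Equivalently, $\tau_n$ is the anchored maximal flow of first passage percolation, see \cite{Ke,RT}. The heights of the interface above $x\in\Lambda$ form the nonempty set
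$$\mathcal Z_x=\big\{z\in\Z:\ \{(x,z),(x,z+1)\}\in S\big\}.$$
Our main result says that these heights are not concentrated around any deterministic profile.

\begin{theo}\label{deloc}
Assume \eqref{ass}. There is a constant $C$ such that for all integers $n\ge3$ and $w\ge1$,
$$\frac1{n^2}\sum_{x\in\Lambda}\ \max_{h\in\Z}\ \pp\big(\mathcal Z_x\cap[h-w,h+w]\ne\varnothing\big)\le C\Big(\frac{w}{\sqrt{\log n}}\Big)^{1/9}.$$
\end{theo}

The Poincar\'e inequality gives $\var(\tau_n)\le Cn^2$. Our second result improves this order.

\begin{theo}\label{mt}
Assume \eqref{ass}. There is a constant $C$ such that for all $n\ge3$,
$$\var(\tau_n)\le\frac{Cn^2}{\log\log n}.$$
\end{theo}

The predicted height fluctuations are a positive power of $n$, and we do not reach that order. Our results concern zero temperature, and Theorem \ref{deloc} is an average over $x$.

An improvement of the Poincar\'e bound is called superconcentration \cite{C14}. For passage times it is due to Benjamini, Kalai and Schramm \cite{BKS}, with extensions to general weights in \cite{BR,DHS}. Can and Nakajima \cite{CN} carried the method to the frog model. Their argument has three parts. A spatial average makes every influence small, an entropy inequality turns small influences into a variance bound, and a lattice animal estimate controls sums of local quantities along the optimizer.

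For minimal cuts, Dembin and Garban \cite{DG} proved superconcentration when the boundary is free to move vertically. For an anchored cut the spatial average is the obstacle. A unit translation has a cost of order $n^{d-2}$, which must be compared with $n^{(d-1)/2}$, and these orders coincide exactly when $d=3$. We keep the three-part scheme of \cite{CN} and replace the rigid translation by the translation of a random region with a rough boundary.

\subsection{Sketch of the proof}
Suppose that the interface often visits a deterministic set $\kE$ of edges. We split space by a random, roughly vertical sheet, and translate the interface and the weights on one side of it by a short vector $k$. Repairing the interface along the sheet costs $O(|k|n)$.

The sheet is built in $N\asymp\log n$ generations. In each generation it bulges to the left or to the right on every tile, according to a fair coin. The coin decides whether a thin region, called a core, is translated. Thus it decides which of two copies of $\kE$ the new interface visits in that core. We lower the weights on the visited copy and raise them on the other one. This can be done so that, after averaging over the coin, \emph{the law of the weights is exactly unchanged}. The expected gain is therefore at most the expected cost.

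Bulges of aspect ratio $\e=N^{-1/2}$ keep the area of the sheet within a constant factor of that of a flat one. If $\kE$ is a layer of thickness $w$, each generation gains about $n\sqrt{\e/w}$, and we need $|k|\asymp w$. Hence $N\sqrt{\e/w}\lesssim w$, that is, $w\gtrsim\sqrt{\log n}$. The lattice animal bound ensures that few edges of the interface have weights too extreme to respond to the perturbation. A variant of the same estimate shows that the influences are small, and the entropy inequality then gives Theorem \ref{mt}.

The balance between a random gain and a boundary cost is the Imry--Ma argument \cite{IM}. The recursive bulges are adapted from the polygon construction of Ding and Wirth \cite{DW} for the random field Ising model, which is related to the matching problems of \cite{AKT,LS}. Transforming the disorder together with the configuration is an idea used in \cite{DZ,BGP}. The law-preserving perturbation is what lets us use all scales at once, although the energy is a nonlinear and nonlocal function of the weights.

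\subsection{Disorder chaos}
Write $J_e=\Psi(g_e)$, where the $g_e$ are independent standard Gaussian variables and $\Psi$ is increasing. For $\rho\in[0,1)$, let $S^\rho$ be the interface obtained from $g^\rho=\rho g+\sqrt{1-\rho^2}\,\hat g$, where $\hat g$ is an independent copy of $g$. By Chatterjee's link between superconcentration and chaos \cite{C14}, a small perturbation replaces almost the whole interface.

\begin{cor}\label{chaos}
Assume \eqref{ass}. There is a constant $C$ such that for all $n\ge3$ and $\rho\in[0,1)$,
$$\E|S\cap S^\rho|\le Cn^2\big((1-\rho)\log\log n\big)^{-1/9}.$$
\end{cor}

\subsection{Notation}
\begin{itemize}
\item The positive constants $c,C$ depend only on the law of $J_e$ and may vary between occurrences. We assume that $n$ is large, since bounded $n$ only affects $C$.
\item Distances are measured in the supremum norm, and $|k|_1$ is the $\ell^1$ norm.
\item We put $p_e=\pp(e\in S)$ and $\kC_\delta=\{v\in\kC:\dist(v,\Z^3\setminus\kC)\ge\delta n\}$.
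\item An edge is identified with its set of endpoints. The \emph{lower endpoint} of $\{v,v+e_i\}$ is $v$. For $A\subset\Z^3$, $\partial A$ is the set of edges with exactly one endpoint in $A$.
\item $\Phi$ and $\varphi$ are the standard Gaussian distribution function and density. By \eqref{ass}, $c\varphi\le\Psi'\le C$.
\end{itemize}

\subsection{Organization of this paper}
Section 2 collects estimates on the area of the interface, the lattice animal bound and two Gaussian tools. Section 3 contains the main estimate and the proof of Theorem \ref{deloc}. Theorem \ref{mt} and Corollary \ref{chaos} are proved in Section 4.

\section{Preliminaries}

\subsection{Estimates on the area of the interface}

\begin{lem}\label{area}
The minimizer exists and is almost surely unique. Moreover:
\begin{itemize}
\item[(i)] $|S|\le Cn^2$, and the lower endpoints of the edges of $S$ lie in a connected set of at most $Cn^2$ vertices that contains the origin;
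\item[(ii)] every cube of side $r\ge1$ meets at most $Cr^2$ edges of $S$.
\end{itemize}
\end{lem}
\begin{proof}
Comparing with $\sigma^0$, we may restrict to cuts with at most $(b/a)n^2$ edges. Represent each edge by its dual closed plaquette. Suppose that a connected component of the cut does not touch the flat interface outside $\kC$. Then it is a cycle modulo $2$, so it bounds a finite subset of $\kC$. Flipping the spins in that subset deletes the component and lowers the energy.

We may therefore assume that the cut, together with the curve of length $4n$ that bounds the outer flat interface, is connected. Only finitely many such cuts exist. This gives existence and (i). Uniqueness holds because $J_e$ has a density.

For (ii), enlarge the cube by one unit and set all spins in its intersection with $\kC$ equal to $1$. At most $Cr^2$ edges of the new cut touch this intersection, and the cut is unchanged elsewhere. Minimality gives the bound.
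\end{proof}

In particular, we can fix an integer $H\le Cn^2$ such that $S$ always lies strictly between the heights $-H$ and $H$. The next lemma excludes large walls near the boundary. Its proof is the reflection argument of Kesten \cite{Ke} and Zhang \cite{Zh}.

\begin{lem}\label{wall}
For $\delta\in(0,1/4]$,
$$\sum_{e\not\subset\kC_\delta}p_e\le C(\delta+n^{-1/13})n^2 .$$
\end{lem}
\begin{proof}
Let $\ell=\lfloor n^{1/3}\rfloor$ and let $D\subset\Lambda$ be a square of side $\ell$. Consider configurations on $D\times\Z$ that equal $1$ at heights $\le-H$ and $0$ at heights $\ge H$, and count only edges inside $D\times\Z$. Let $\sigma_D$ be one with minimal energy, and call this energy $\tau(D)$. The edges of $S$ inside $D\times\Z$ have total weight at least $\tau(D)$.

The cut of $\sigma_D$ has at most $C\ell^2$ edges. If $\sigma_D$ were constant on a horizontal layer with cut edges both above and below it, we could erase the cut on one side. Hence the cut lies within $C\ell^2$ consecutive heights.

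Among the squares $D'$ obtained by deleting at most $\sqrt\ell$ outer rings from $D$, there is one whose lateral boundary (its outer ring times $\Z$) contains at most $C\ell^{3/2}$ cut edges. These edges determine the restriction $\beta$ of $\sigma_D$ to that boundary. Thus $(D',\beta)$ lies in a deterministic family $\kF$ of at most $\exp(C\ell^{3/2}\log n)$ pairs. We keep in $\kF$ only the pairs that extend to a configuration on $D'\times\Z$ whose cut has at most $C\ell^2$ edges, all within $C\ell^2$ consecutive heights.

For $(D',\beta)\in\kF$, let $\tau(D',\beta)$ be the minimal energy in $D'\times\Z$ of a configuration of the above kind that extends $\beta$. Its minimizer always has at most $C\ell^2$ cut edges, so $\tau(D',\beta)$ is a $C\ell$-Lipschitz function of $g$. Since $\tau(D)\ge\min_\kF\tau(D',\beta)$, Gaussian concentration gives
\begin{equation}\label{w1}
\E\tau(D)\ge\min_{\kF}\E\tau(D',\beta)-C\ell^{7/4}\sqrt{\log n}.
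\end{equation}

Fix $(D',\beta)\in\kF$, let $\ell'$ be the side of $D'$, and translate $\beta$ vertically so that its range of heights contains $0$. Tile a square in $\Lambda$ by $\lfloor n/\ell'\rfloor^2$ copies of $D'$. Impose on them reflected copies of $\beta$, so that adjacent tiles are mirror images. Use the minimizer in each tile and $\sigma^0$ elsewhere. No edge between two tiles is cut, so
$$\E\tau_n\le(n/\ell')^2\,\E\tau(D',\beta)+Cn\ell^2 .$$
Together with \eqref{w1} and $\ell'\ge\ell-2\sqrt\ell$, this yields
$$\E\tau(D)\ge(\ell/n)^2\,\E\tau_n-C\ell^{7/4}\sqrt{\log n}.$$
The base of $\kC_\delta$ contains at least $(1-C\delta-C\ell/n)(n/\ell)^2$ disjoint squares of side $\ell$. Hence the edges of $S$ inside $\kC_\delta$ have expected total weight at least $\E\tau_n-C(\delta+n^{-1/13})n^2$. Every other edge of $S$ has weight at least $a$, and the lemma follows.
\end{proof}

\subsection{The maximal weight of lattice animals}
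We use the following estimate, which is also the starting point of \cite[Section 2.2]{CN}.

\begin{lem}\cite[Lemma 6.8]{DHS}\label{animal}
Mark the vertices of $\Z^3$ independently with probability $p$. For $L\geq1$, let $N_L$ be the largest number of marked vertices in a connected set of at most $L+1$ vertices containing the origin. Then $\E N_L\le CLp^{1/3}$.
\end{lem}

For $s\in(0,1)$, define $\lambda$ by $\pp(|g_e|>\lambda)=s^3$. We call an edge $e$ \emph{$s$-extreme} if $|g_e|>\lambda$.

\begin{lem}\label{extreme}
The expected number of $s$-extreme edges in $S$ is at most $Csn^2$. If $e$ is not $s$-extreme, then $\Psi'\ge cs^4$ on $[g_e-1,g_e+1]$.
\end{lem}
\begin{proof}
Mark a vertex if it is the lower endpoint of an $s$-extreme edge. The marks are independent and have probability at most $3s^3$. Lemmas \ref{area}(i) and \ref{animal} give the first claim. For the second, $s^3\le e^{-\lambda^2/2}$ and $(\lambda+1)^2/2\le2\lambda^2/3+2$, so $\varphi(\lambda+1)\ge cs^4$.
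\end{proof}

\subsection{Entropy and a Gaussian coupling}
The next lemma combines the Falik--Samorodnitsky inequality \cite{FS} with the Gaussian logarithmic Sobolev inequality, as in \cite{BR}.

\begin{lem}\label{ent}
Let $F$ be a nonconstant Lipschitz function of independent standard Gaussian variables $g_1,\dots,g_m$. Put
$$\Delta_i=\E(F\mid g_1,\dots,g_i)-\E(F\mid g_1,\dots,g_{i-1}).$$
Then
$$\var(F)\,\log\frac{\var(F)}{\sum_i(\E|\Delta_i|)^2}\le2\,\E|\nabla F|^2 .$$
\end{lem}
\begin{proof}
By \cite{FS} (see also \cite[Lemma 3.3]{DHS}), the left side is at most $\sum_i{\rm Ent}(\Delta_i^2)$, where ${\rm Ent}(X)=\E(X\log X)-\E X\log\E X$. The logarithmic Sobolev inequality bounds this sum by $2\sum_{i,j}\E(\partial_j\Delta_i)^2$. For fixed $j$, the variables $\partial_j\Delta_i$ are orthogonal and add up to $\partial_jF$.
\end{proof}

\begin{lem}\label{push}
There is a function $t:\R\to(0,1]$ with the following properties. If $Z$ is standard Gaussian, then $Z+t(Z)$ has density $(1+\frac12\sgn z)\varphi(z)$, and $\pp(t(Z)<s)\le4s$ for every $s>0$.
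\end{lem}
\begin{proof}
The required distribution function is $\tilde\Phi(z)=\Phi(z)-\frac12\Phi(-|z|)$. Put $t(z)=\tilde\Phi^{-1}(\Phi(z))-z$, which is positive. Since $\tilde\Phi'\le1$,
$$t(z)\ge\tilde\Phi(z+t(z))-\tilde\Phi(z)=\tfrac12\Phi(-|z|).$$
The variable $2\Phi(-|Z|)$ is uniform on $[0,1]$, which gives the probability bound.

The inequality $t(z)\le1$ is equivalent to $\Phi(z+1)-\Phi(z)\ge\frac12\Phi(-|z+1|)$. For $-1\le z\le0$ the left side exceeds $1/4$. For other $z$ the inequality follows from $\Phi(y-1)\le\Phi(y)/3$ for $y\le0$, which holds at $y=0$ and extends by log-concavity.
\end{proof}

\section{Proof of Theorem \ref{deloc}}

\subsection{The random sheet}
Put
$$N=\lfloor\tfrac12\log_8n\rfloor,\qquad\e=N^{-1/2},\qquad\ell_j=8^{1-j}n\quad(1\le j\le N).$$
Note that $\ell_N\ge\sqrt n$. The construction has two versions, indexed by $\kappa\in\{1,2\}$. For $v\in\R^3$, let $u(v)=v_1$ if $\kappa=1$, and $u(v)=(v_1,v_3)$ if $\kappa=2$.

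Let $U$ be uniform on $[0,n)^\kappa$ and $V$ uniform on $[-2n,3n]$. The \emph{tiles} of generation $j$ are the sets $U+\ell_j(i+[0,1)^\kappa)$ with $i\in\Z^\kappa$. Each tile $T$ has a centre $c_T$ and a fair random sign $\xi_T\in\{-1,1\}$. All these variables are independent of each other and of $g$. Define functions on $\R^\kappa$ by $\gamma_0\equiv V$ and
$$\gamma_j(u)=\gamma_{j-1}(u)+\sum_{T\text{ of generation }j}\xi_T\,\e\,\big(\ell_j-2|u-c_T|_\infty\big)_+ .$$
Every $\gamma_j$ is Lipschitz with constant $2\e N=2\sqrt N$. The \emph{core} of a tile $T$ of generation $j$ is
$${\rm core}(T)=\big\{v\in\R^3:\ |u(v)-c_T|_\infty\le\ell_j/4,\ \ |v_2-\gamma_{j-1}(u(v))|\le\e\ell_j/8\big\}.$$
It depends only on $U$, $V$ and the signs of earlier generations. Finally, let
$$A_0=\{v\in\Z^3:\ v_2<\gamma_N(u(v))\}.$$

\begin{lem}\label{sheet}
For both values of $\kappa$, the following hold.
\begin{itemize}
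\item[(i)] The $3n^{1/4}$-neighbourhoods of the cores are pairwise disjoint. The lattice points in the neighbourhood of ${\rm core}(T)$ all lie in $A_0$ if $\xi_T=1$, and all lie outside $A_0$ if $\xi_T=-1$.
\item[(ii)] Every $v\in\kC$ lies in a core of generation $j$ with probability $2^{-\kappa}\e\ell_j/(20n)$.
\item[(iii)] For every edge $e$, $\pp(e\in\partial A_0)\le1/n$.
\end{itemize}
\end{lem}

The proof is given in Section \ref{sec:lem}.

\subsection{The main estimate and the proof of Theorem \ref{deloc}}
A \emph{window} is a finite set $W$ of edges together with a vertex $v_W$, its \emph{anchor}, that is within distance $n^{1/4}$ of all their endpoints.

\begin{prop}\label{main}
Let $\delta\in[n^{-1/2},1/4]$, $B\ge1$, $M\ge1/n$, and let $k\in\Z^3$ satisfy $1\le|k|_1\le n^{1/4}$. Let $\kW$ be a deterministic family of at most $Bn^2$ disjoint windows with anchors in $\kC_\delta$, and let $\kE$ be their union. Assume that
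\begin{itemize}
\item[(E1)] $\kE\cap(\kE+k)=\varnothing$;
\item[(E2)] for one value of $\kappa$, every realization of the sheet, every $j$ and every tile $T$ of generation $j$,
$$\sum_{W:\ v_W\in{\rm core}(T)}|W|\le M\ell_j^2 .$$
\end{itemize}
Put
$$\eta=\frac1{n^2}\sum_{W\in\kW}\pp(S\cap W\ne\varnothing),\qquad L=\frac1{n^2}\sum_{e\in\kE}(p_{e+k}+p_{e-k}).$$
Then
$$\eta^6\le CB^5\Big(L+\frac{|k|_1}{\delta}\sqrt{\frac MN}\Big).$$
\end{prop}

\begin{proof}[Proof of Theorem \ref{deloc} assuming Proposition \ref{main}]
Put $r=w/\sqrt{\log n}$, $\delta=r^{1/6}$ and $K=\lceil r^{-2/3}\rceil$. We may assume that $\delta\le1/4$, since otherwise the claim is trivial. For each $x$, let $h(x)$ attain the maximum in the theorem. For $x$ in the base of $\kC_\delta$, take the window
$$W_x=\big\{\{(x,z),(x,z+1)\}:\ |z-h(x)|\le w\big\}$$
with anchor $(x,h(x))$. We use $\kappa=1$. A core of generation $j$ then meets at most $(\ell_j/2+1)(\e\ell_j/4+1)\le\e\ell_j^2$ vertical lattice lines. So (E2) holds with $M=3w\e$, and we may take $B=1$.

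The sets $\kE+i(2w+1)e_3$, $i\in\Z$, are disjoint, and $\sum_ep_e\le Cn^2$. Hence for some $i\in\{1,\dots,K\}$ the vector $k=i(2w+1)e_3$ satisfies (E1) and $L\le C/K$. Proposition \ref{main} gives
$$\eta^6\le C\Big(\frac1K+\frac{Kw^{3/2}}{\delta N^{3/4}}\Big)\le C\Big(\frac1K+\frac{Kr^{3/2}}{\delta}\Big)\le Cr^{2/3}.$$
The columns outside $\kC_\delta$ contribute at most $C\delta\le Cr^{1/9}$ to the average in the theorem.
\end{proof}

\subsection{Proof of Proposition \ref{main}}
Let $R$ be uniform on $[\delta n/4,\delta n/2]$ and independent of everything else, and put
$$A=\{v\in A_0:\ \dist(v,\Z^3\setminus\kC)>R\}.$$
We call the collection $(U,V,R,(\xi_T))$ the \emph{pattern}. It is independent of $g$, and so of $S$. By Lemma \ref{sheet}(iii), every edge satisfies
\begin{equation}\label{bd}
\pp(e\in\partial A)\le\frac1n+\frac4{\delta n}\le\frac5{\delta n}.
\end{equation}

\subsubsection{Translating a part of the interface}
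Let $\sigma$ be the minimizer for $g$. Define an admissible configuration by
$$\sigma'(v)=\sigma(v-k)\quad(v\in A),\qquad\sigma'(v)=\sigma(v)\quad(v\notin A).$$
Put $\iota(e)=e$ if $e\cap A=\varnothing$, and $\iota(e)=e-k$ if both $e$ and $e-k$ are contained in $A$. We call these two kinds of edges \emph{regular}. The map $\iota$ is injective, and it sends the regular edges of $\partial\sigma'$ into $S$.

Let $Y$ be the number of irregular edges of $\partial\sigma'$. For each edge $e$, choose a connected set $P(e)$ of at most $|k|_1+2$ edges that contains $e$ and $e-k$, in such a way that $P(e+v)=P(e)+v$. If $e$ meets $A$, then $P(e)$ lies inside $\kC$. An irregular edge $e\in\partial\sigma'$ is of one of two types:
\begin{itemize}
\item $e\subset A$, in which case $e-k\in S$ and $P(e)$ contains an edge of $\partial A$;
\item $e\in\partial A$, in which case $\sigma$ is not constant on $P(e)$, so $P(e)$ contains an edge of $S$.
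\end{itemize}
Each edge belongs to $P(e)$ for at most $3(|k|_1+2)$ edges $e$. Since $A$ is independent of $S$, \eqref{bd} gives
\begin{equation}\label{cost}
\E Y\le4(|k|_1+2)\,\frac5{\delta n}\,\E|S|\le\frac{C|k|_1n}{\delta}.
\end{equation}

\subsubsection{Perturbing the weights}
Condition on the pattern. Only finitely many tiles have a core that contains an anchor, and from now on we consider only these. For such a tile $T$ of generation $j$, let $D_T$ be the union of the windows anchored in its core. Put
$$D_T'=D_T-\xi_Tk,\qquad m_T=M\ell_j^2\ge\max\{|D_T|,1\}.$$
By (E1) and Lemma \ref{sheet}(i), all the sets $D_T$ and $D_T'$ are disjoint. Write $g(D)=\sum_{e\in D}g_e$. Let $g_T^*$ be additional independent standard Gaussian variables, and set
$$Z_T=\frac{g(D_T')-g(D_T)+\sqrt{2m_T-2|D_T|}\;g_T^*}{\sqrt{2m_T}} .$$
This is the component of a standard Gaussian vector along a unit vector. We move that Gaussian vector by $t(Z_T)$ in this direction, with $t$ as in Lemma \ref{push}. On the edges, the result is
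$$\tilde g_e=\begin{cases}g_e-t(Z_T)/\sqrt{2m_T}&\text{if }e\in D_T,\\ g_e+t(Z_T)/\sqrt{2m_T}&\text{if }e\in D_T',\\ g_e&\text{if $e$ is in none of these sets.}\end{cases}$$

The orthogonal components are unchanged, so the moved vector has density $1+\frac12\sgn Z_T$ with respect to the Gaussian law. We integrate out the additional coordinates. Given the pattern, the law of $\tilde g$ then has density
\begin{equation}\label{dens}
\prod_T\Big(1+\psi_T\big(\tilde g(D_T')-\tilde g(D_T)\big)\Big)
\end{equation}
with respect to the law of $g$, where
$$\psi_T(y)=\tfrac12\,\E\sgn\big(y+\sqrt{2m_T-2|D_T|}\,g_T^*\big).$$
The function $\psi_T$ is odd and depends only on $j$ and $|D_T|$.

Finally, put $g'_e=\tilde g_{\iota(e)}$ for regular edges, and give the irregular edges fresh independent standard Gaussian values.

\begin{lem}\label{law}
The field $g'$ has the same law as $g$.
\end{lem}

This lemma is also proved in Section \ref{sec:lem}.

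\subsubsection{The energy balance}
We use $\sigma'$ as a competitor for the weights $\Psi(g'_e)$. This gives
$$\tau_n(g')\le\sum_{e\in S}\Psi(\tilde g_e)+bY=\tau_n(g)-X_-+X_++bY,$$
where
$$X_-=\sum_T\sum_{e\in S\cap D_T}\big(\Psi(g_e)-\Psi(\tilde g_e)\big),\qquad X_+=\sum_T\sum_{e\in S\cap D_T'}\big(\Psi(\tilde g_e)-\Psi(g_e)\big).$$
All the summands are nonnegative. By Lemma \ref{law} and \eqref{cost},
\begin{equation}\label{bal}
\E X_-\le\E X_++\frac{C|k|_1n}{\delta}.
\end{equation}

By Lemma \ref{sheet}(ii), the quantity
$$\omega=\sum_{j=1}^N\frac{\pp(v_W\text{ lies in a core of generation }j)}{\sqrt{2M\ell_j^2}}=\frac{2^{-\kappa}}{20\sqrt2}\cdot\frac{\sqrt N}{n\sqrt M}$$
is the same for all windows $W$. Since $t\le1$ and $\Psi'\le C$, each summand of $X_+$ is at most $C/\sqrt{2m_T}$. The pattern is independent of $S$, so
\begin{equation}\label{loss}
\E X_+\le C\omega\sum_{W\in\kW}\ \sum_{e\in W}(p_{e+k}+p_{e-k})=C\omega Ln^2 .
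\end{equation}

Fix $s\in(0,1)$. Let $G_W$ be the event that $S\cap W$ contains an edge that is not $s$-extreme. By Lemma \ref{extreme},
$$\sum_W\pp(G_W)\ge(\eta-Cs)n^2 .$$
Suppose that $v_W\in{\rm core}(T)$. If $G_W$ occurs and $t(Z_T)\ge s$, the same lemma shows that $W$ contributes at least $cs^5/\sqrt{2m_T}$ to $X_-$. Given the pattern, these two events occur together with probability at least $\pp(G_W)-4s$, by Lemma \ref{push}. Therefore
\begin{equation}\label{gain}
\E X_-\ge cs^5\omega\sum_W\big(\pp(G_W)-4s\big)\ge cs^5\omega\,(\eta-C_1Bs)\,n^2
\end{equation}
for a constant $C_1\ge1$.

We may assume that $\eta>0$. Choose $s=\eta/(2C_1B)$, which is less than $1$ because $\eta\le B$. Inserting \eqref{loss} and \eqref{gain} into \eqref{bal} and dividing by $\omega n^2$, we obtain
$$c\,\frac{\eta^6}{B^5}\le CL+\frac{C|k|_1}{\delta}\sqrt{\frac MN}.$$
This proves the proposition. \hfill$\square$

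\subsection{Proof of Lemmas \ref{sheet} and \ref{law}}\label{sec:lem}

\subsubsection{Proof of Lemma \ref{sheet}}
(i) Let $T$ have generation $j$, let $v$ be within distance $3n^{1/4}$ of its core, and write $u=u(v)$. Since $\ell_j\ge\sqrt n$ and $\gamma_{j-1}$ is $2\sqrt N$-Lipschitz, for large $n$ we have
\begin{equation}\label{nb}
|u-c_T|_\infty\le0.26\,\ell_j,\qquad|v_2-\gamma_{j-1}(u)|\le\e\ell_j/4 .
\end{equation}
The first inequality separates the neighbourhoods within one generation. It also gives $\xi_T(\gamma_j(u)-\gamma_{j-1}(u))\ge0.48\,\e\ell_j$. Hence
\begin{equation}\label{side}
\xi_T\big(\gamma_j(u)-v_2\big)\ge0.23\,\e\ell_j .
\end{equation}

For $i\ge j$ we have $|\gamma_i-\gamma_j|\le\e\ell_j/7$ everywhere. Taking $i=N$ in this bound and using \eqref{side} proves the statement about $A_0$. Next, apply \eqref{nb} to a core of a later generation. Every point $v'$ in its neighbourhood satisfies
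$$|v'_2-\gamma_j(u(v'))|\le\e\ell_j\Big(\frac17+\frac1{32}\Big)<0.23\,\e\ell_j .$$
By \eqref{side}, $v'\neq v$.

(ii) The first condition in the definition of a core holds for some tile of generation $j$ with probability $2^{-\kappa}$. Given $U$ and the signs, the second condition requires $V$ to lie in an interval of length $\e\ell_j/4$. This interval is contained in $[-2n,3n]$, because $1\le v_2\le n$ and $|\gamma_{j-1}-V|\le8\e n/7$.

(iii) Let $e=\{v,v'\}$ and $\Delta=\gamma_N(u(v))-\gamma_N(u(v'))$. Given $U$, the variable $\Delta$ is a sum of at most $2N$ independent signs with coefficients bounded by $2\e$. So $\E\Delta^2\le8N\e^2=8$. Moreover, $\Delta$ does not depend on $V$, and the event $e\in\partial A_0$ requires $V$ to lie in an interval of length at most $1+|\Delta|$. Its probability is thus at most $(1+\sqrt8)/(5n)\le1/n$. \hfill$\square$

\subsubsection{Proof of Lemma \ref{law}}
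Condition on the pattern and fix a tile $T$ that appears in \eqref{dens}. The edges of $D_T$, $D_T+k$ and $D_T-k$ lie within distance $3n^{1/4}$ of ${\rm core}(T)$. They are at distance more than $R$ from the complement of $\kC$, because the anchors lie in $\kC_\delta$. We apply Lemma \ref{sheet}(i).

If $\xi_T=1$, these three sets lie inside $A$. Then $\iota$ maps $D_T$ onto $D_T-k=D_T'$ and $D_T+k$ onto $D_T$. If $\xi_T=-1$, they are disjoint from $A$. Then $\iota$ fixes $D_T$ and $D_T+k=D_T'$. In both cases,
$$\tilde g(D_T')-\tilde g(D_T)=\xi_T\big(g'(D_T)-g'(D_T+k)\big).$$
Recall that $\iota$ is injective and $\psi_T$ is odd. By \eqref{dens}, the conditional law of $g'$ given the pattern has density
$$\prod_T\Big(1+\xi_T\,\psi_T\big(g'(D_T)-g'(D_T+k)\big)\Big)$$
with respect to the law of $g$.

For a tile of generation $j$, the set $D_T$ and the function $\psi_T$ depend only on $U$, $V$ and the signs of generations before $j$. Averaging over the signs of generation $N$ therefore removes all the factors of that generation. We then average over generations $N-1,\dots,1$ in turn. The resulting density is identically $1$. \hfill$\square$

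\section{Proof of Theorem \ref{mt} and Corollary \ref{chaos}}

\subsection{The influences are small}
Theorem \ref{deloc} says nothing about the vertical parts of the interface, which also contribute to the variance. To treat all edges together, we use the version $\kappa=2$ of the sheet and allow $k$ to point in a non-vertical direction.

\begin{prop}\label{infl}
We have $\sum_ep_e^2\le Cn^2(\log n)^{-1/100}$.
\end{prop}
\begin{proof}
Put $\theta=\delta=N^{-1/100}$ and $K=\lceil\theta^{-12}\rceil$, and let
$$\kH=\{e\subset\kC_\delta:\ p_e\ge\theta\}.$$
By Lemmas \ref{area}(i) and \ref{wall},
\begin{equation}\label{split}
\sum_ep_e^2\le C\theta n^2+\sum_{e\in\kH}p_e .
\end{equation}
Lemma \ref{area} also shows that $|\kH|\le Cn^2/\theta$, and that a cube of side $r$ meets at most $Cr^2/\theta$ edges of $\kH$.

For every edge $e$, Lemma \ref{area}(ii) gives $\sum_{k\in\{1,\dots,K\}^3}(p_{e+k}+p_{e-k})\le CK^2$. So we can choose $k\in\{1,\dots,K\}^3$ with
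\begin{equation}\label{kk}
\sum_{e\in\kH}(p_{e+k}+p_{e-k})\le\frac{Cn^2}{\theta K}.
\end{equation}
Let $\kE=\kH\setminus(\kH+k)$, which satisfies (E1). Every $e\in\kH\setminus\kE$ has $p_{e-k}\ge\theta$, so \eqref{kk} gives
\begin{equation}\label{rest}
|\kH\setminus\kE|\le\frac{Cn^2}{\theta^2K}\le C\theta n^2 .
\end{equation}

Regard each edge of $\kE$ as a window anchored at its lower endpoint, and take $\kappa=2$. Since $\gamma_{j-1}$ is $2\sqrt N$-Lipschitz, a core of generation $j$ is covered by $C\sqrt N$ cubes of side $\ell_j$. Hence (E2) holds with $M=C\sqrt N/\theta$. We apply Proposition \ref{main} with $B=C/\theta$. Using \eqref{kk} and $N^{-1/4}=\theta^{25}$, we get
$$\Big(\frac1{n^2}\sum_{e\in\kE}p_e\Big)^6\le\frac C{\theta^5}\Big(\frac1{\theta K}+\frac{K}{\theta^{3/2}N^{1/4}}\Big)\le C\theta^6 .$$
Together with \eqref{split} and \eqref{rest}, this gives $\sum_ep_e^2\le C\theta n^2$.
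\end{proof}

\subsection{Proof of Theorem \ref{mt}}
By Lemma \ref{area}, $\tau_n$ is a Lipschitz function of finitely many $g_e$. Almost everywhere,
\begin{equation}\label{grad}
\partial_e\tau_n=\Psi'(g_e)\,\mathbf 1\{e\in S\}.
\end{equation}
In particular, $\E|\nabla\tau_n|^2\le Cn^2$.

Resampling $g_e$ changes $\tau_n$ by at most $b$. It leaves $\tau_n$ unchanged unless $e$ belongs to the old or the new interface. The corresponding martingale difference therefore satisfies $\E|\Delta_e|\le2bp_e$. Lemma \ref{ent} and Proposition \ref{infl} yield
$$\var(\tau_n)\,\log\frac{\var(\tau_n)}{Cn^2(\log n)^{-1/100}}\le Cn^2 .$$
If $\var(\tau_n)\le n^2(\log n)^{-1/200}$, we are done. Otherwise the logarithm on the left is at least $c\log\log n$, and the theorem follows. \hfill$\square$

\subsection{Proof of Corollary \ref{chaos}}
Put $I(\rho)=\E\langle\nabla\tau_n(g),\nabla\tau_n(g^\rho)\rangle$. The Hermite expansion shows that $I$ is a power series with nonnegative coefficients and that $\var(\tau_n)=\int_0^1I(\rho)\,d\rho$, see \cite{C14}. Hence $I(\rho)\le\var(\tau_n)/(1-\rho)$.

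By \eqref{grad} and Lemma \ref{extreme}, an edge of $S\cap S^\rho$ that is $s$-extreme in neither field contributes at least $cs^8$ to the inner product. The same lemma bounds the expected number of the remaining edges of $S\cap S^\rho$. With Theorem \ref{mt}, we obtain
$$\E|S\cap S^\rho|\le Csn^2+\frac{Cn^2}{s^8(1-\rho)\log\log n}.$$
Take $s=((1-\rho)\log\log n)^{-1/9}$ if this number is less than $1$. Otherwise the claim follows from $|S|\le Cn^2$. \hfill$\square$

\end{document}
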